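\documentclass[12pt]{amsart}
\usepackage{amssymb,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\HZ}{c_{\mathrm{HZ}}}
\DeclareMathOperator{\Hom}{Hom}
\setlist[enumerate,1]{label={(\alph*)}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{pr}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\title[Infinite Hofer--Zehnder capacity]{A disc cotangent bundle of infinite Hofer--Zehnder capacity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a closed orientable manifold $N$ such that every neighbourhood of the zero section of $T^*N$ has infinite Hofer--Zehnder capacity. This answers in the negative the question of whether bounded subsets of cotangent bundles of closed manifolds always have finite capacity. As applications, we obtain a bounded set of infinite capacity in a non-exact magnetic cotangent bundle, and a closed symplectic manifold of infinite capacity whose symplectic class is rational.
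\end{abstract}

\maketitle

\section{Introduction}

A basic problem about a conservative mechanical system is to decide which of its energy levels carry periodic motions. The phase space of such a system is the cotangent bundle $\pi\colon T^*N\to N$ of a closed manifold, with its canonical symplectic form $\omega$. In the presence of a magnetic field, given by a closed 2-form $\sigma$ on $N$, one uses instead
\[
\omega_\sigma:=\omega+\pi^*\sigma .
\]
The standard approach to the problem goes through the \emph{Hofer--Zehnder capacity} $\HZ$, which measures how large a compactly supported Hamiltonian can be without having a non-constant orbit of period at most one. If all bounded open sets have finite capacity, then almost every compact regular level of every Hamiltonian carries a periodic orbit \cite{HZ}.

It is a long-standing question whether the disc bundle $D^*N$ has finite capacity for every closed manifold $N$; see \cite{Problems} for a recent statement. Our main result is that it does not.

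\begin{thm}\label{thm:main}
There is a closed orientable aspherical manifold $N$ such that
\[
\HZ(\mathcal U,\omega)=\infty
\]
for every open neighbourhood $\mathcal U\subset T^*N$ of the zero section.
\end{thm}

Finiteness has been established in many cases. It holds for tori \cite{HZ}, and Irie \cite{Irie} proved it whenever $N$ has a circle action with non-contractible orbits. Albers, Frauenfelder and Oancea \cite{AFO} proved it when the Hurewicz map $\pi_2(N)\to H_2(N)$ is non-zero, and Frauenfelder and Pajitnov \cite{FP} when $N$ is rationally inessential; see also \cite{BDHO}. In the magnetic case, Groman and Merry \cite{GM} proved that on an orientable $N$ all compact sets have finite capacity, and even finite $\pi_1$-sensitive capacity, if $\sigma$ is not weakly exact. That theorem was the starting point of this paper. Our construction shows that ``not weakly exact'' cannot be replaced by ``not exact'', even if orbits in all homotopy classes are counted.

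\begin{thm}\label{thm:magnetic}
On the manifold $N$ of Theorem \ref{thm:main} there is a closed, non-exact 2-form $\sigma$ such that $\HZ(D^*_rN,\omega_\sigma)=\infty$ for all large $r$.
\end{thm}

The known compact symplectic manifolds of infinite capacity go back to Zehnder's tori \cite{Zehnder}, which were generalised extensively by Usher \cite{Usher}. They contain an interval of hypersurfaces without closed characteristics, and this is caused by irrational periods of the symplectic form. That mechanism is unavailable in an exact manifold. To our knowledge, Theorem \ref{thm:main} gives the first Liouville domain of infinite capacity.

Let us describe the proof. A function $f$ of the momenta on $T^*\T^m$ has no fast periodic orbits when its gradient avoids the rays $[1,\infty)\cdot v$, $v\in\Z^m\setminus\{0\}$. The obvious way to arrange this is to spread $f$ over a large region. The support then has large volume, so it cannot fit in a fixed compact manifold. The main technical result, Theorem \ref{thm:thin}, says that large volume is not needed. There are such functions on $\R^j\times\R^k$, of any height, whose supports lie over arbitrarily thin neighbourhoods of the coordinate 2-planes in $\R^j$. They come from an explicit 2-complex and the $s$-cobordism theorem.

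It remains to fit these long, thin supports into one disc bundle. We take $N$ to be a flat $\T^j$-bundle, and use its monodromy twice. First, unipotent monodromy makes every momentum in a suitable translate of the coordinate planes short somewhere in the universal cover of the base, and we slide the support there. Second, a generic translate of the planes is disjoint from all its images under the monodromy, so the support does not overlap itself in $T^*N$. No Floer theory is used.

Two earlier ideas influenced this argument. Abbondandolo, Bramham, Hryniewicz and Salom\~ao \cite{ABHS} showed, by a different construction, that a domain of small volume may have only long closed characteristics. The use of a lattice action to embed a large set in a quotient appears in an observation of Polterovich that is central to Guth's work on polydiscs \cite{Guth}.

The same functions show that irrationality is also unnecessary for closed manifolds.

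\begin{thm}\label{thm:closed}
There is a closed symplectic nilmanifold with rational symplectic class and infinite Hofer--Zehnder capacity.
\end{thm}

\begin{rem}
The dimension of $N$ is very large, and we have not tried to reduce it. In particular we say nothing about surfaces of higher genus. Nor does Theorem \ref{thm:main} disprove almost existence or the Weinstein conjecture in $T^*N$. It shows that they cannot be deduced in general from a bound on the capacity of the disc bundle.
\end{rem}

\emph{Outline:} Section \ref{sec:prelim} contains the definitions and two elementary lemmas. The manifold $N$ is built in Section \ref{sec:N}. In Section \ref{sec:main} we state Theorem \ref{thm:thin} and deduce Theorem \ref{thm:main} from it. Theorem \ref{thm:thin} is proved in Section \ref{sec:thin}, and Theorems \ref{thm:magnetic} and \ref{thm:closed} in Section \ref{sec:applications}.

\section{Preliminaries}\label{sec:prelim}

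\subsection{The Hofer--Zehnder capacity}
Let $\mathcal U$ be a symplectic manifold without boundary. A smooth compactly supported function $H\colon \mathcal U\to[0,\infty)$ is \emph{admissible} if $H^{-1}(0)$ and $H^{-1}(\max H)$ have non-empty interior and the flow of $H$ has no non-constant periodic orbit of period at most $1$. The capacity $\HZ(\mathcal U)$ is the supremum of $\max H$ over admissible $H$. It is monotone under symplectic embeddings of codimension zero, and it scales linearly with the symplectic form.

We write $D^*_rY$ for the open disc cotangent bundle of radius $r$ of a Riemannian manifold $Y$, and $D^*Y=D_1^*Y$. The open ball of radius $R$ in $\R^k$ is $B^k(R)$.

\subsection{Slow functions}

\begin{df}
A smooth compactly supported function $f\colon\R^m\to[0,A]$ is \emph{slow of height $A$} if it equals $A$ on a non-empty open set and $\nabla f$ never takes a value $\lambda v$ with $\lambda\ge1$ and $v\in\Z^m\setminus\{0\}$.
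\end{df}

Let $P=\R^j$ with its standard lattice, and let $\T^j$ be the dual torus, so that $T^*\T^j=\T^j\times P$.

\begin{lem}\label{lem:toric}
For all $k$ and $R$ there is $R'$ with the following property. If $\Omega\subset P$ is open and $\Omega\times(-R,R)^k$ contains the support of a slow function of height $A$, then
\[
\HZ\big(\T^j\times\Omega\times D^*B^k(R')\big)\ge A.
\]
\end{lem}

\begin{proof}
Regard the slow function $f$ as a Hamiltonian on $T^*\T^{j+k}$. Its flow is linear on each torus, with velocity $\nabla f$. An orbit is therefore non-constant and $\tau$-periodic exactly when $\tau\nabla f\in\Z^{j+k}\setminus\{0\}$, and so $f$ is admissible. Action-angle coordinates embed $\T^k\times(-R,R)^k$ in a bounded subset of $T^*\R^k$. A linear symplectic rescaling maps this subset into some $D^*B^k(R')$.
\end{proof}

\subsection{Fibred cotangent lifts}
We call a smooth map $e$ between Riemannian manifolds \emph{expanding} if $|de(v)|\ge|v|$ for all tangent vectors $v$.

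\begin{lem}\label{lem:lift}
Let $\Omega\subset P$ be open, let $Y$ be a Riemannian $k$-manifold, and let $e_p\colon B^k(R')\to Y$, $p\in\Omega$, be a smooth family of expanding embeddings. Then there is a symplectic embedding
\[
\T^j\times\Omega\times D^*B^k(R')\longrightarrow \T^j\times P\times D^*Y
\]
covering the map $(p,q)\mapsto(p,e_p(q))$.
\end{lem}

\begin{proof}
Exchanging positions and momenta identifies $\T^j\times P$ with the quotient of $T^*P$ by the constant integral 1-forms. The cotangent lift of the open embedding $(p,q)\mapsto(p,e_p(q))$ commutes with the addition of these forms, because the embedding preserves $p$. Hence it descends to the quotients. It sends a point with $T^*B^k(R')$-component $\eta$ to a point with $T^*Y$-component $\eta\circ(de_p)^{-1}$, which has norm at most $|\eta|$.
\end{proof}

Throughout the paper $\Sigma^j\subset\R^j$ is the union of the coordinate 2-planes, that is, the set of vectors with at most two non-zero coordinates. We put $\Sigma^j(R)=\Sigma^j\cap[-R,R]^j$.

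\section{The manifold $N$}\label{sec:N}

\subsection{A non-positively curved base}
We first realise a prescribed pattern of commutation in a closed manifold of non-positive curvature. The construction uses reflection groups in the manner of Davis \cite{Davis}. The homomorphism at the end of the proof is a variant of the relation between right-angled Artin and Coxeter groups found in \cite{DJ}.

\begin{pr}\label{pr:base}
Let $\cT$ be a finite subset of a group $G$, with at least two elements. There are a closed Riemannian 4-manifold $B_0$ of non-positive sectional curvature, with fundamental group $\Gamma_0$, and a homomorphism $\rho'\colon\Gamma_0\to G$ such that:
\begin{enumerate}
\item every $T\in\cT$ has two preimages $\gamma_T,\gamma'_T\in\Gamma_0$, and $\gamma_T$ commutes with $\gamma'_S$ whenever $T$ commutes with $S$;
\item there is a faithful representation $\rho''\colon\Gamma_0\to\mathrm{GL}_n(\Z)$ for some $n\ge2$;
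\item $\Gamma_0$ retracts onto the fundamental group of a closed orientable hyperbolic surface.
\end{enumerate}
\end{pr}

\begin{proof}
A flat two-dimensional cone of angle greater than $2\pi$ can be smoothed in an arbitrarily small neighbourhood of its tip, keeping the curvature non-positive. Indeed, one uses $dr^2+h(r)^2d\theta^2$ with $h$ convex.

Glue $4|\cT|$ unit squares cyclically around a common vertex and smooth the cone point. The result is a right-angled polygon $Q$ with $4|\cT|$ sides. Each side $s$ has a flat collar $s\times[0,\frac12]$, and non-adjacent sides have disjoint collars. Label every second side, using the symbols $s_T,t_T$ for $T\in\cT$. Let $Q'$ be another copy of $Q$, with labels $s'_T,t'_T$.

We modify $Q\times Q'$ once for each ordered pair $(T,S)$ of non-commuting elements of $\cT$. The codimension two face $s_T\times s'_S$ has a neighbourhood $s_T\times s'_S\times[0,\frac12]^2$, and these neighbourhoods are pairwise disjoint. In the last factor, remove the corner square $[0,\frac14]^2$ and insert two such squares, so that five squares meet at $(\frac14,\frac14)$. Then smooth this cone point. The effect is to truncate the face $s_T\times s'_S$.

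We obtain a contractible manifold with corners $Y$ of non-positive curvature. Its facets meet at right angles and have product collars. Let $\cF$ be the set of facets, where the old facets keep the names of the corresponding sides. The facets $s_T$ and $s'_S$ now meet if and only if $T$ and $S$ commute. All other incidences between pairs of old facets are unchanged.

Let $W$ be the right-angled Coxeter group generated by $\cF$, in which two generators commute when the facets meet. Glue copies of $Y$, indexed by $(\Z/2)^{\cF}$, by identifying the copies $c$ and $c+f$ along the facet $f$. This gives a closed manifold $B_0$ of non-positive curvature with
\[
\Gamma_0=\ker\big(W\to(\Z/2)^{\cF}\big).
\]
The Tits representation of $W$ is faithful and has integer entries. For both facts see \cite{Davis}. This proves (b). Killing all generators except the sides of $Q$ retracts $W$ onto the reflection group of $Q$. It therefore retracts $\Gamma_0$ onto the fundamental group of the surface obtained in the same way from $Q$. This surface is orientable and has negative Euler characteristic, which proves (c).

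For (a), let $f\in\cF$ act on $(\Z/2)^{\cF}\times G$ by $(c,g)\mapsto(c+f,g)$, with one exception. If $f=s_T$ and $c_{t_T}=0$, or if $f=s'_T$ and $c_{t'_T}=0$, it acts by
\[
(c,g)\longmapsto\big(c+f,\;T^{(-1)^{c_f}}g\big).
\]
These maps are involutions. They commute when the facets meet. Indeed, $s_T$ misses $t_T$ and all the other $s_S$, the same holds for the primed facets, and $s_T$ meets $s'_S$ only if $T$ and $S$ commute. So $W$ acts. The subgroup $\Gamma_0$ acts on $\{0\}\times G$ by left multiplications, and this defines $\rho'$. The elements $\gamma_T=(t_Ts_T)^2$ and $\gamma'_T=(t'_Ts'_T)^2$ both map to $T$. If $T$ and $S$ commute, then each of $s_T,t_T$ commutes with each of $s'_S,t'_S$.
\end{proof}

\subsection{The torus bundle}\label{sec:bundle}
Let $\cO=\Z[\sqrt[5]{2}]$ and $\A=\cO\otimes\R\cong\R\times\mathbb C\times\mathbb C$. We fix a $\Z$-basis of $\cO$. It identifies $\A^m$ with $\R^{5m}$ and $\cO^m$ with $\Z^{5m}$. Each standard basis vector $a$ of $\R^{15}=\A^3$ lies in one of the three summands, say the one with index $i(a)$. For $l\ne i(a)$ consider the elementary matrix
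\[
T_{a,l}\in\mathrm{SL}_3(\cO),\qquad T_{a,l}(p)=p+p_l\,a ,
\]
where $p_l\in\A$ is the $l$th component of $p$. Note that $T_{a,l}$ commutes with $T_{b,l}$ and with $T_{a,l'}$, whenever these are defined. We apply Proposition \ref{pr:base} to the set $\cT$ of all these matrices, and keep the resulting $B_0,\Gamma_0,\rho',\rho'',n$ from now on.

Put
\[
P'=\A^3,\quad P''=\A^n,\quad P=P'\oplus P'',\quad U=\Hom_{\A}(P',P''),
\]
and let $U_\Z=\Hom_\cO(\cO^3,\cO^n)$. The group $\Gamma=U_\Z\rtimes\Gamma_0$ acts on $P$ and on $\widetilde B=\widetilde B_0\times U$, where $\widetilde B_0$ is the universal cover, by
\begin{align*}
(C,\gamma)\cdot(p',p'')&=\big(\rho'(\gamma)p',\ \rho''(\gamma)p''+C\rho'(\gamma)p'\big),\\
(C,\gamma)\cdot(x,Z)&=\big(\gamma x,\ \rho''(\gamma)Z\rho'(\gamma)^{-1}+C\big).
\end{align*}
The second action is free, proper and cocompact. The first preserves the standard lattice, so $\Gamma$ also acts on the dual torus $\T^j$. We define
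\[
N=(\T^j\times\widetilde B)/\Gamma,\qquad\text{so that}\qquad T^*N=(\T^j\times P\times T^*\widetilde B)/\Gamma .
\]
This is a closed aspherical manifold. If it is not orientable, we replace $\Gamma$ by a subgroup of index two, which affects nothing below. The dimensions $j=\dim P=15+5n$ and $k=\dim\widetilde B=4+15n$ satisfy $k\ge j+8$.

Choose Euclidean norms $|\cdot|_x$ on $P'$ and $P''$ that depend smoothly and $\Gamma_0$-equivariantly on $x\in\widetilde B_0$. Give $U$ the corresponding Hilbert--Schmidt norms. Adding $|dZ|_x^2$ to the metric of $\widetilde B_0$ gives a $\Gamma$-invariant metric on $\widetilde B$. The norms
\begin{equation}\label{eq:norm}
|p|_{(x,Z)}=|p'|_x+|p''-Zp'|_x
\end{equation}
on $P$ are $\Gamma$-equivariant. Hence bounds on \eqref{eq:norm} and on the norm of the $T^*\widetilde B$-component define a compact subset of $T^*N$.

The ring $\cO$ was introduced for the sake of the next lemma.

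\begin{lem}\label{lem:generic}
For almost every $p_0\in P$, the set $p_0+\Sigma^j$ is disjoint from $g(p_0+\Sigma^j)$ for all $g\in\Gamma\setminus\{1\}$.
\end{lem}

\begin{proof}
Since $\rho''$ is faithful, $g-1$ is a non-zero matrix over $\cO$. Its real rank is therefore at least $5$. If $E,E'$ are coordinate planes and $g(p_0+E)$ meets $p_0+E'$, then $(g-1)p_0$ lies in $gE+E'$, which has dimension at most $4$. So it suffices that $p_0$ avoid countably many proper linear subspaces.
\end{proof}

\subsection{Making momenta short}

\begin{pr}\label{pr:short}
For all $R,\eta>0$ there are $p_*\in P'$, an open neighbourhood $\Omega'\subset P'$ of $p_*+\Sigma^{15}(R)$, and a smooth map $\psi\colon\Omega'\to\widetilde B_0$ such that $|p'|_{\psi(p')}<\eta$ for all $p'\in\Omega'$.
\end{pr}

\begin{proof}
Represent $\gamma_T$ and $\gamma_T'$ by based loops in $B_0$. Lift their periodic extensions to paths $\ell_T,\ell'_T\colon\R\to\widetilde B_0$ that pass through the base point at time $0$. If $T$ and $S$ commute, the loops $\gamma_T$ and $\gamma'_S$ extend to a map of a torus. Its lift $\phi_{T,S}\colon\R^2\to\widetilde B_0$ restricts to $\ell_T$ and $\ell'_S$ on the axes, and
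\[
\phi_{T,S}(t+m,t'+m')=\gamma_T^m(\gamma'_S)^{m'}\phi_{T,S}(t,t'),\qquad m,m'\in\Z .
\]
By equivariance of the norms there is a constant $C$ such that
\begin{equation}\label{eq:flat}
|p'|_{\phi_{T,S}(t,t')}\le C\,\big|T^{-\lfloor t\rfloor}S^{-\lfloor t'\rfloor}p'\big|,
\end{equation}
where the norm on the right is the standard one.

Let $p_*=(\epsilon,\epsilon,\epsilon)\in\A^3$, with $\epsilon>0$ real and small. Call a continuous map $\psi$ from a subset of $\Sigma^{15}(R)$ to $\widetilde B_0$ \emph{short} if $|p_*+v|_{\psi(v)}<\eta$ for all $v$.

Given distinct basis vectors $a,b$, choose $l\notin\{i(a),i(b)\}$. On the affine plane $p_*+\R a+\R b$ the commuting matrices $T=T_{a,l}$ and $S=T_{b,l}$ act as the translations by $\epsilon a$ and $\epsilon b$. By \eqref{eq:flat}, the map
\[
\psi_{ab}(ta+t'b)=\phi_{T,S}(t/\epsilon,t'/\epsilon)
\]
satisfies $|p_*+v|_{\psi_{ab}(v)}=O(\epsilon)$. So it is short when $\epsilon$ is small.

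These maps need not agree on the axes. On the axis $\R a$, each of them is one of the four maps $ta\mapsto\ell_T(t/\epsilon)$ or $ta\mapsto\ell'_S(t/\epsilon)$, with $T=T_{a,l}$ and $S=T_{a,l'}$. Any such $T$ and $S$ commute, and both act on $p_*+\R a$ as the translation by $\epsilon a$. By \eqref{eq:flat}, the homotopy
\[
ta\longmapsto\phi_{T,S}\big((1-\tau)t/\epsilon,\ \tau t/\epsilon\big),\qquad 0\le \tau\le 1,
\]
consists of short maps when $\epsilon$ is small. So the four maps are homotopic through short maps, relative to the origin. Choose one of them for each axis.

Let $E\subset\Sigma^{15}(R)$ be the coordinate square in the plane of $a$ and $b$, and let $E_1\subset E$ be the union of its two axes. The map $\psi_{ab}$ and the homotopies to the chosen maps together define a map on $E\times\{0\}\cup E_1\times[0,1]$. There is a continuous map from $E$ to this space that sends $v\in E_1$ to $(v,1)$ and whose first component is as close to the identity as we wish. By compactness, the composite is short. These composites agree on the axes, so they define a short map on $\Sigma^{15}(R)$. Since $\widetilde B_0$ is diffeomorphic to $\R^4$, we can extend it to a neighbourhood and smooth it, keeping the strict inequality. Finally, translate its domain by $p_*$.
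\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\subsection{Slow functions with thin support}
The proof of the next result is given in Section \ref{sec:thin}. It is essential that $R$ does not depend on $\delta$.

\begin{thm}\label{thm:thin}
Let $j\ge3$, $k\ge j+8$ and $A>0$. There is $R>0$ such that for every $\delta>0$ there is a slow function of height $A$ on $\R^j\times\R^k$ supported in
\[
\big\{p\in\R^j \mid \operatorname{dist}(p,\Sigma^j(R))<\delta\big\}\times(-R,R)^k .
\]
\end{thm}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:embedding}
Let $\mathcal K\subset T^*N$ be the compact set on which both \eqref{eq:norm} and the norm of the $T^*\widetilde B$-component are at most $1$. For every $A>0$ we shall find an open subset of $\mathcal K$ of capacity at least $A$. This proves the theorem, since a fibrewise dilation maps $\mathcal K$ into any given neighbourhood of the zero section and multiplies $\omega$ by a constant.

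\emph{Choice of constants.} Given $A$, take $R$ from Theorem \ref{thm:thin} and then $R'$ from Lemma \ref{lem:toric}. By cocompactness there is $D\ge1$ such that, on each of $P'$, $P''$ and $U$, the norms $|\cdot|_x$ and $|\cdot|_{x'}$ differ by a factor of at most $D$ whenever $d(x,x')\le R'$. Apply Proposition \ref{pr:short} with
\[
\eta=(D+D^2R')^{-1}
\]
to get $p_*$, $\Omega'$ and $\psi$.

Let $\Omega_0\subset P$ be the open set of $(p',p'')$ such that $p'\in\Omega'$ and the three components of $p'$ in $\A^3\cong\R^3\times\mathbb C^3\times\mathbb C^3$ are all non-zero. The last condition removes three subspaces of codimension at least $3$, and almost every translate of $\Sigma^j$ misses them. Moreover $\Sigma^j(R)$ projects onto $\Sigma^{15}(R)$. So we can choose $p_0$ near $(p_*,0)$ that satisfies Lemma \ref{lem:generic} and has $p_0+\Sigma^j(R)\subset\Omega_0$.

There is a smooth map $Z\colon\Omega_0\to U$ with $Z(p)p'=p''$. In each of the three factors of $\A$ we can take $p''(p')^*/|p'|^2$.

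\emph{The embedding.} Since $\widetilde B_0$ is contractible, we can choose linear isometries $\R^4\cong T_x\widetilde B_0$ and $\iota_x\colon\R^{k-4}\to(U,|\cdot|_x)$ depending smoothly on $x$. For $p\in\Omega_0$ put $x=\psi(p')$ and define
\[
e_p(v,w)=\big(\exp_x(v),\ Z(p)+D\,\iota_x(w)\big),\qquad (v,w)\in \R^4\times\R^{k-4}.
\]
In non-positive curvature $\exp_x$ is an expanding diffeomorphism. By the choice of $D$, it follows that $e_p$ is an expanding embedding of $B^k(R')$. For $q\in B^k(R')$, formula \eqref{eq:norm} gives
\begin{equation}\label{eq:bounded}
|p|_{e_p(q)}\le D|p'|_x+D^2R'|p'|_x<1 .
\end{equation}

Let $\Omega_\delta$ be the $\delta$-neighbourhood of $p_0+\Sigma^j(R)$, with $\delta$ so small that its closure lies in $\Omega_0$. Lemma \ref{lem:lift} gives a symplectic embedding
\begin{equation}\label{eq:embedding}
\T^j\times\Omega_\delta\times D^*B^k(R')\longrightarrow\T^j\times P\times D^*\widetilde B .
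\end{equation}
By \eqref{eq:bounded}, its image projects into $\mathcal K$.

\emph{Injectivity in the quotient.} For all small $\delta$ the points $e_p(q)$ lie in one compact subset of $\widetilde B$. Only finitely many $g\in\Gamma$ fail to displace this subset from itself. By Lemma \ref{lem:generic}, each of them other than the identity displaces the compact set $p_0+\Sigma^j(R)$. After decreasing $\delta$, each of them displaces $\Omega_\delta$. The composite of \eqref{eq:embedding} with the projection to $T^*N$ is then injective.

A translate of a slow function is slow. By Theorem \ref{thm:thin} and Lemma \ref{lem:toric}, the domain of \eqref{eq:embedding} therefore has capacity at least $A$. \qed

\section{Proof of Theorem \ref{thm:thin}}\label{sec:thin}

Fix $j\ge3$. The \emph{support} of a vector in $\R^j$ is the set of indices of its non-zero coordinates. For a set of indices $J$, we write $y_J$ for the projection of $y\in\R^j$ to $\R^J$. The topological content of Theorem \ref{thm:thin} is the following statement.

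\begin{pr}\label{pr:manifold}
There are a closed hypersurface $X\subset\R^{j+8}$, a smooth map $\mu\colon X\to\Sigma^j(6)\subset\R^j$ and a constant $C_0$ with the following properties. Let $\nu\in\R^j$ be a unit vector with support $J$, and put
\[
X^J=\{x\in X\mid |\mu_i(x)|<6\text{ for all }i\in J\}.
\]
\begin{enumerate}
\item The function $\nu\cdot\mu$ has no critical point in $X^J\setminus\mu_J^{-1}(0)$.
\item There are smooth functions $\varphi$ on $X$, arbitrarily $C^0$-close to $\nu\cdot\mu$, which have no critical point in $X^J$, agree with $\nu\cdot\mu$ where $|\mu_J|\ge1$, and satisfy $|d\varphi|\le C_0$.
\end{enumerate}
\end{pr}

Thus, although $\mu$ has two-dimensional image, the critical points of each linear function of $\mu$ near the origin can be removed. We first construct a polyhedron with the corresponding homotopical property and then thicken it to $X$. Theorem \ref{thm:thin} is deduced in Section \ref{sec:function}.

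\subsection{A polyhedron over the coordinate planes}
In this subsection the indices $i,l$ are taken modulo $j$. Start with the graph that has vertices $v_1,\dots,v_j$ and one edge $e_{il}$ from $v_i$ to $v_l$ for each \emph{ordered} pair $i\ne l$. Let $C_{il}=C_{li}$ be the circle $e_{il}\cup e_{li}$. For each pair with $l\notin\{i,i+1\}$, attach two loops $a^+_{il},a^-_{il}$ at $v_i$, and then attach a 2-cell $\Delta_{il}$ along the closed path
\[
a^+_{il}\,a^-_{il}\,e_{i,i+1}\,e_{i+1,l}\,e_{il}^{-1}.
\]
Call the resulting complex $M_0$. It contains the wedges of circles
\[
M_i^\pm=\bigcup_l C_{il}\ \cup\ \bigcup_l a^\pm_{il}.
\]
Let $\widehat M_i^\pm$ be obtained from $M_i^\pm$ by attaching a new disc along each loop $a^\pm_{il}$. All these are subcomplexes of the finite 2-complex $M=M_0\cup\bigcup_{i,\pm}\widehat M_i^\pm$.

Cut $\R$ at the points $-6,0,6$, and give $\R^j$ the product cell structure. Then $\Sigma^j(6)$ is a subcomplex. To each of its closed cells $Q$ we assign a subcomplex $M_Q\subset M$ as follows:
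\begin{itemize}
\item to the origin, $M_0$;
\item to the segment from $0$ to $\pm6$ on the $i$th axis, $M_i^\pm$;
\item to the point $\pm6$ on the $i$th axis, $\widehat M_i^\pm$;
\item to every cell of the $(i,l)$-plane that is not contained in an axis, $C_{il}$.
\end{itemize}
If $Q'$ is a face of $Q$, then $M_Q\subset M_{Q'}$. Put
\[
K=\bigcup_Q Q\times M_Q\subset\R^j\times M .
\]

Fix a unit vector $\nu$ with support $J$, and a number
\begin{equation}\label{eq:epsilon}
0<\epsilon<\tfrac14\min_{i\in J}|\nu_i| .
\end{equation}
Consider the sets
\begin{align*}
O&=\{y\in\R^j\mid |y_J|\le\tfrac12,\ |\nu\cdot y|\le\epsilon\},\\
O_\pm&=\{y\in O\mid\nu\cdot y=\pm\epsilon\}.
\end{align*}
For any space equipped with a map to $\R^j$, we use these sets as subscripts to denote their preimages.

\begin{lem}\label{lem:complex}
The inclusions $K_{O_\pm}\subset K_O$ are homotopy equivalences, and $K_O$ has the homotopy type of a connected graph.
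\end{lem}

\begin{proof}
Replacing $\nu$ by $-\nu$ exchanges $O_+$ and $O_-$, so it suffices to treat $O_+$. For $i\in J$ let $s_i$ be the sign of $\nu_i$.

\emph{Step 1: the space $K_O$.} Scaling $y_J$ to zero retracts $K_O$ onto $K\cap\{y_J=0\}$. The projection of this set to $M$ has image
\[
M^J=M_0\cup\bigcup_{i\notin J}\big(\widehat M_i^+\cup\widehat M_i^-\big).
\]
Its fibres over $M_0$ are star-shaped about the origin, and its other fibres are points. So the projection $K_O\to M^J$ is a homotopy equivalence.

\emph{Step 2: the space $K_{O_+}$.} For $i\in J$ let $y^i$ be the point $\epsilon/\nu_i$ on the $i$th axis. The set $\Sigma^j(6)\cap O_+$ consists of these points, the segments $[y^i,y^l]$ joining them, and further segments attached at one end to some $y^i$. The parts of $K$ over the latter segments retract into the fibres over the $y^i$. So $K_{O_+}$ retracts onto
\[
\bigcup_{i\in J}\{y^i\}\times M_i^{s_i}\ \cup\bigcup_{i,l\in J,\ i\neq l}[y^i,y^l]\times C_{il}.
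\]
Collapse every segment $[y^i,y^l]\times\{\mathrm{pt}\}$. The fibres of the quotient map are points, segments or stars, so it is a homotopy equivalence. The quotient is a connected graph $F$ with vertices $v_i$, $i\in J$. It has the edges $e_{il}$ for $i,l\in J$, the loops $a^{s_i}_{il}$ for $i\in J$, and one further loop $b_{il}$ at $v_i$ for each $i\in J$ and $l\notin J$. The inclusion $K_{O_+}\subset K_O$ corresponds to the map $F\to M^J$ that sends $b_{il}$ to $e_{il}e_{li}$ and is the inclusion on the other edges.

\emph{Step 3: this map is a homotopy equivalence.} We simplify $M^J$. For $i\in J$, collapse each $\Delta_{il}$ from its free edge $a_{il}^{-s_i}$. For $i\notin J$, contract the discs bounded by $a_{il}^\pm$. The cell $\Delta_{il}$ then becomes a triangle expressing the relation
\begin{equation}\label{eq:triangle}
e_{il}\simeq e_{i,i+1}\,e_{i+1,l}.
\end{equation}
The only other triangle that can contain $e_{il}$ is $\Delta_{i-1,l}$. Since $J$ is non-empty, its complement is a union of proper cyclic intervals. Going through each interval in increasing order, we can collapse every $\Delta_{il}$ from the edge $e_{il}$, which is free when its turn comes. Finally, contract the forest formed by the edges $e_{i,i+1}$, $i\notin J$.

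We are left with a graph whose vertices are the $v_i$, $i\in J$. Its edges are the loops $a_{il}^{s_i}$ and the $e_{il}$, with $i\in J$ and no restriction on $l$. Suppose $l\notin J$ and $i\in J$, and let $l^+$ be the first element of $J$ after $l$. By \eqref{eq:triangle}, the edge $e_{li}$ has been sent to $e_{l^+i}$, or to a constant path if $l^+=i$. Hence the map from $F$ to this graph is the identity on the connected subgraph formed by the $a_{il}^{s_i}$ and the $e_{il}$ with $i,l\in J$. It sends each remaining loop $b_{il}$ to the corresponding remaining edge $e_{il}$, followed by a path in that subgraph. Such a map is a homotopy equivalence.
\end{proof}

\subsection{Proof of Proposition \ref{pr:manifold}}
We use three classical results.
\begin{itemize}
\item A surjection between compact Euclidean neighbourhood retracts with contractible point preimages is a homotopy equivalence \cite{Lacher}.
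\item The Whitehead group of a free group vanishes \cite{Stallings}.
\item The relative $s$-cobordism theorem \cite{Kervaire,Milnor}: a compact connected $h$-cobordism of dimension at least $6$ with zero torsion, which is a product along its side boundary, has a product structure extending the given one.
\end{itemize}

\emph{Step 1: construction of $X$ and $\mu$.} Embed $M$ piecewise linearly in $\R^5$. Using smooth regular neighbourhoods \cite{Hirsch}, choose smooth compactly supported functions $\chi_Q\colon\R^5\to[0,1]$ such that $\{\chi_Q\ge r\}$ is a regular neighbourhood of $M_Q$ for every $r\in(0,1)$. By taking smaller neighbourhoods for cells of higher dimension, we arrange that
\begin{equation}\label{eq:monotone}
\chi_Q\le\chi_{Q'}\quad\text{whenever $Q'$ is a face of $Q$.}
\end{equation}
For the cells of $\R^j$ that are not in $\Sigma^j(6)$, put $\chi_Q=0$.

For $c\in\{-6,0,6\}$ let $\beta_c\colon\R\to[0,1]$ be a smooth function that equals $1$ near $c$, is non-increasing in $|t-c|$, and vanishes for $|t-c|\ge\frac12$. For each of the four complementary intervals $I$, let $\beta_I$ equal $1-\sum_c\beta_c$ on $I$ and $0$ elsewhere. Taking products gives a smooth partition of unity $\{\beta_Q\}$ on $\R^j$, indexed by the cells. Put
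\[
\beta(y,z)=\sum_Q\beta_Q(y)\chi_Q(z).
\]
By \eqref{eq:monotone}, $\beta$ does not decrease when a coordinate $y_i\in[c-\frac12,c+\frac12]$ moves towards $c$. Outside these three intervals, $\beta$ is locally independent of $y_i$.

Choose a regular value $r\in(0,1)$ of $\beta$, and define
\[
V=\{(y,z,w)\in\R^j\times\R^5\times\R^3\mid\beta(y,z)-|w|^2\ge r\},\qquad X=\partial V .
\]
Let $\vartheta\colon\R\to\R$ be a smooth function with $\vartheta^{-1}(c)=[c-\frac12,c+\frac12]$ for $c\in\{-6,0,6\}$, and with $\vartheta'>0$ elsewhere. Define $\mu\colon V\to\R^j$ by $\mu_i=\vartheta(y_i)$.

Where $0<|\mu_i|<6$, the vector field $\partial/\partial y_i$ is tangent to $X$. It increases $\mu_i$ and fixes the other components of $\mu$. This proves (a).

\emph{Step 2: comparison with $K$.} Let $K^r=\bigcup_QQ\times\{\chi_Q\ge r\}$. Suppose that $\mu(y,z,w)$ lies in the relative interior of a cell $Q$. Then $\beta_{Q''}(y)\ne0$ only for cells $Q''$ that have $Q$ as a face, and so $\chi_Q(z)\ge\beta(y,z)\ge r$. Hence $(\mu,z)$ maps $V$ to $K^r$. In particular $\mu$ takes values in $\Sigma^j(6)$.

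This map is onto and has star-shaped fibres. The centre of a fibre is the point where $w=0$ and each coordinate $y_i$ collapsed by $\vartheta$ equals the corresponding $c$; there $\beta=\chi_Q(z)$. The inclusion $K\subset K^r$ is a homotopy equivalence over $O$ and over $O_\pm$, by the gluing lemma applied cell by cell. So Lemma \ref{lem:complex} holds for $V_{O_\pm}\subset V_O$ as well, once we know that these spaces are manifolds with corners.

To see that they are, let $\varphi_0=\nu\cdot\mu$, and consider a point with
\begin{equation}\label{eq:side}
\tfrac12\le|\mu_J|\le1,\qquad|\varphi_0|\le2\epsilon .
\end{equation}
By \eqref{eq:epsilon}, the vector $\mu_J$ has exactly two non-zero coordinates $i,l$, and $(\mu_i,\mu_l)$ is not proportional to $(\nu_i,\nu_l)$. Therefore a combination $\zeta$ of $\partial/\partial y_i$ and $\partial/\partial y_l$ satisfies
\begin{equation}\label{eq:zeta}
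\zeta(|\mu_J|)=0,\qquad\zeta(\varphi_0)=1,
\end{equation}
and $\zeta$ is tangent to $X$. Also, $\pm\epsilon$ are regular values of $\varphi_0$ on the parts of $V$ and $X$ where $|\mu_J|\le1$, by Step 1. So $V_O$ and $X_O$ are compact cobordisms from $V_{O_-}$ to $V_{O_+}$ and from $X_{O_-}$ to $X_{O_+}$. The flow of $\zeta$ makes their side boundaries $\{|\mu_J|=\frac12\}$ into products. These are empty if $J$ has one element.

\emph{Step 3: $X_O$ is a product.} The locus $w=0$ has codimension three in both $V_O$ and $X_O$. Its complement in $V_O$ retracts, radially in $w$, onto its complement in $X_O$. The same holds over $O_\pm$. Hence all six spaces are connected, and the inclusions identify their fundamental groups with one free group $\Pi$.

Let $S$ be the side boundary $V_O\cap\{|\mu_J|=\frac12\}$. The boundary of $V_O$ is the union of $V_{O_+}\cup X_O$ and $V_{O_-}\cup S$, and the latter retracts onto $V_{O_-}$. With coefficients in $\Z[\Pi]$, Poincar\'e--Lefschetz duality and Step 2 give
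\[
H_*(V_O,V_{O_+}\cup X_O)\cong H^{j+8-*}(V_O,V_{O_-}\cup S)=0 .
\]
Since also $H_*(V_O,V_{O_+})=0$, the exact sequence of the triple and excision give $H_*(X_O,X_{O_+})=0$. The same holds for $O_-$. So $X_O$ is an $h$-cobordism of dimension $j+7$ with free fundamental group. By the $s$-cobordism theorem, there is a function $\varphi_1\colon X_O\to[-\epsilon,\epsilon]$ without critical points that agrees with $\varphi_0$ near the whole boundary. Extend it to $X$ by $\varphi_0$. By (a), the extension has no critical point in $X^J$.

\emph{Step 4: the derivative bound.} Let $h$ be a diffeomorphism of $\R$ that is the identity outside $[-2\epsilon,2\epsilon]$ and has $0<h'\le3$. Choose it with $h'$ so small on $[-\epsilon,\epsilon]$ that $|d(h\circ\varphi_1)|\le1$ on $X_O$. Let $\alpha\colon[0,\infty)\to[0,1]$ be a fixed smooth function that equals $1$ near $[0,\frac12]$ and $0$ on $[1,\infty)$. Put
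\[
\varphi=\varphi_1+\alpha(|\mu_J|)\,(h\circ\varphi_1-\varphi_1).
\]
In the region \eqref{eq:side} we have $\varphi_1=\varphi_0$, and \eqref{eq:zeta} gives $\zeta(\varphi)=1-\alpha+\alpha h'>0$. Near every other point, $\varphi$ equals $h\circ\varphi_1$ or $\varphi_1$. So $\varphi$ has no critical point in $X^J$. It agrees with $\varphi_0$ where $|\mu_J|\ge1$, and $|\varphi-\varphi_0|\le4\epsilon$ everywhere. Finally, $|d\varphi|\le1$ on $X_O$, while outside $X_O$
\[
|d\varphi|\le\big(3+\max|\alpha'|\big)\max|d\mu| .
\]
This bound is independent of $\nu$ and $\epsilon$, which proves (b). \qed

\subsection{Construction of the slow function}\label{sec:function}
We now prove Theorem \ref{thm:thin}. Since $k\ge j+8$, the manifold $X$ has a tubular neighbourhood $X\times\{|u|<2\}$ in $\R^k$. We write its points as $s=(x,u)$. The construction has two parameters $\Lambda,L\ge1$. The first will depend only on $A$, and the second will be chosen large in terms of $\delta$.

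\emph{Step 1: a family of functions on $X$.} Put $\eta=1/(3AL)$. Let $\mathcal S$ be the set of non-zero $\xi\in\R^j$ such that
\begin{itemize}
\item $|\xi|\le2$;
\item every non-zero coordinate of $\xi$ has absolute value at least $\eta$;
\item $\xi$ is proportional to a non-zero integer vector of norm at most $6AL$.
\end{itemize}
This is a finite disjoint union of compact radial segments $\mathcal S_\nu$, indexed by their unit directions $\nu$. Choose smooth functions $\alpha_\nu\colon\R^j\to[0,1]$ with disjoint supports, such that $\alpha_\nu$ equals $1$ on $\mathcal S_\nu$ and is supported within $\eta/2$ of it. For each $\nu$ take a function $\varphi_\nu$ from Proposition \ref{pr:manifold}(b), and put
\begin{align*}
G(\xi,x)&=\sum_\nu\alpha_\nu(\xi)\,(\nu\cdot\xi)\,\big(\varphi_\nu(x)-\nu\cdot\mu(x)\big),\\
\Phi(\xi,x)&=\xi\cdot\mu(x)+G(\xi,x).
\end{align*}
We take each $\varphi_\nu$ so close to $\nu\cdot\mu$ that $G$ and its first two derivatives in $\xi$ have norm at most $\frac1{10}$. Observe that
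\begin{equation}\label{eq:onS}
\Phi(\xi,\cdot)=|\xi|\,\varphi_\nu\qquad\text{for }\xi\in\mathcal S_\nu .
\end{equation}
Observe also that for $|\xi|\le2$ the norm $|d_x\Phi|$ has a bound that depends only on $C_0$ and $\mu$.

\emph{Step 2: the Legendre transform.} For $y\in\R^j$ and $s=(x,u)$ define
\[
F(y,s)=\min_{\xi\in\R^j}\Big(\Phi(\xi,x)+\tfrac12|\xi|^2-\xi\cdot y\Big)-|u|^2 .
\]
The expression in brackets is strongly convex in $\xi$. So it has a unique minimiser $\xi=\xi(y,x)$, which depends smoothly on $(y,x)$ and satisfies $y=\mu(x)+\xi+\partial_\xi G$. Thus $F$ is smooth, and
\begin{equation}\label{eq:derivatives}
\partial_yF=-\xi,\qquad d_xF=d_x\Phi(\xi,x).
\end{equation}
Moreover $F$ is within $\frac1{10}$ of $-\frac12|y-\mu(x)|^2-|u|^2$. Hence $\{F\ge-1\}$ is compact, and on this set
\begin{equation}\label{eq:bounds}
|y-\mu(x)|\le\tfrac32,\qquad|\xi|\le2,\qquad|\partial_sF|\le C_1,
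\end{equation}
where $C_1$ does not depend on $A$ or $L$.

\emph{Step 3: rescaling.} Fix a smooth function $\chi\colon\R\to[0,1]$ with $0\le\chi'\le3$ that vanishes on $(-\infty,-1]$ and equals $1$ on $[-\frac12,\infty)$. Fix also a smooth non-decreasing function $\kappa$ that vanishes on $[-3,3]$ and has $\kappa'(t)=1$ for $|t|\ge4$. Choose
\[
\Lambda>\max\{1,\,6A,\,3AC_1\},
\]
and introduce new coordinates
\[
p_i=y_i/L+\Lambda\kappa(y_i),\qquad\bar s=\Lambda s .
\]
Define
\[
f(p,\bar s)=A\,\chi\big(F(y,s)\big),
\]
extended by zero. This function is smooth, and it equals $A$ near the points where $y=\mu(x)$ and $u=0$.

On the support of $f$, the coordinates $y$ and $s$ are bounded independently of $L$. So $p$ and $\bar s$ lie in open cubes whose size $R$ is independent of $L$. By \eqref{eq:bounds}, all but at most two of the $y_i$ satisfy $|y_i|\le\frac32$, and for these $|p_i|\le\frac{3}{2L}$. Thus $f$ has the required support when $L$ is large.

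\emph{Step 4: $f$ is slow.} Suppose that $\nabla f=\lambda v$ at some point, with $\lambda\ge1$ and $v$ a non-zero integer vector. Then $\chi'(F)>0$, so \eqref{eq:bounds} applies. Each partial derivative of $f$ is either zero or at least $1$ in absolute value.

Since $|\partial_{\bar s}f|\le3AC_1/\Lambda<1$, we have $\partial_{\bar s}f=0$. By \eqref{eq:derivatives}, it follows that $x$ is a critical point of $\Phi(\xi,\cdot)$. The other derivatives are
\begin{equation}\label{eq:dp}
\frac{\partial f}{\partial p_i}=-\frac{A\,\chi'(F)\,\xi_i}{1/L+\Lambda\kappa'(y_i)} .
\end{equation}
They do not all vanish, so $\xi\ne0$. Let $J$ be the support of $\xi$. For $i\in J$ the derivative \eqref{eq:dp} is non-zero, and hence at least $1$ in absolute value. This forces $|\xi_i|\ge\eta$. Because $6A/\Lambda<1$, it also forces $|y_i|<4$. By \eqref{eq:bounds} we conclude that $x\in X^J$.

The non-zero coordinates of $\xi$, and those of the points of $\mathcal S$, are all at least $\eta$ in absolute value. So $\alpha_\nu(\xi)\neq0$ only if $\nu$ has support $J$. It follows that $\Phi(\xi,\cdot)=\xi\cdot\mu$ where $|\mu_J|\ge1$. Proposition \ref{pr:manifold}(a) now shows that $|\mu_J(x)|\le1$.

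Hence $|y_i|\le\frac52$ for all $i\in J$, and \eqref{eq:dp} becomes $\partial_pf=-AL\chi'(F)\,\xi$. Thus $\xi$ is proportional to a non-zero integer vector of norm at most $|\partial_pf|\le6AL$. This means that $\xi\in\mathcal S_\nu$ for some $\nu$. By \eqref{eq:onS}, the point $x\in X^J$ is then a critical point of $\varphi_\nu$, contradicting Proposition \ref{pr:manifold}(b). This proves Theorem \ref{thm:thin}, and with it Theorem \ref{thm:main}. \qed

\section{Applications}\label{sec:applications}

\subsection{Magnetic cotangent bundles}

\begin{proof}[Proof of Theorem \ref{thm:magnetic}]
By Proposition \ref{pr:base}(c) there is a smooth map from $B_0$ to a closed oriented hyperbolic surface that has a right homotopy inverse. The pullback $\sigma_0$ of the area form is therefore not exact. The area form of the hyperbolic plane has a bounded primitive, and the lifted map is Lipschitz. So the lift of $\sigma_0$ to $\widetilde B_0$ has a bounded primitive $\theta$.

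Let $\sigma$ be the pullback of $\sigma_0$ to $N$. Before the possible passage to a double cover, the bundle $N\to B_0$ has a section. Finite covers induce injections on real cohomology. Hence $\sigma$ is not exact.

Fibrewise translation by $\theta$, with the appropriate sign, identifies the canonical form on $\T^j\times P\times T^*\widetilde B$ with the lift of $\omega_\sigma$. Compose the embeddings \eqref{eq:embedding} with this translation. It changes neither $p$ nor the base point in $\widetilde B$, so the proof of injectivity in Section \ref{sec:embedding} still applies. Since $\theta$ is bounded, the images for all $A$ lie in one compact subset of $T^*N$.
\end{proof}

\subsection{Closed manifolds with rational symplectic class}

\begin{proof}[Proof of Theorem \ref{thm:closed}]
Take $P$, $U$ and $U_\Z$ as in Section \ref{sec:bundle}, but with $n=10$ and without the group $\Gamma_0$. Then $j=65$. Identify $U$ with $T^*\R^k$, where $k=75$, so that $U_\Z$ becomes the standard lattice. The group $\Z^j\rtimes U_\Z$ acts symplectically on $\T^j\times P\times U$. Here $\Z^j$ acts by translations of $P$, while $U_\Z$ acts linearly on $\T^j\times P$ and by translations on $U$.

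The quotient is a torus bundle over a torus with unipotent monodromy. It is a nilmanifold of the group $(P^*\oplus P)\rtimes U$. The symplectic form is left-invariant and has rational coefficients with respect to the lattice, so its cohomology class is rational.

Since $k\ge j+8$, for each $A$ we obtain $R$ and $R'$ from Theorem \ref{thm:thin} and Lemma \ref{lem:toric}. Choose a linear map $\ell\colon P\to\R^k$ with $|\ell(m)|>2R'$ for all $m\in\Z^j\setminus\{0\}$. Apply Lemma \ref{lem:lift} to the family $e_p(q)=q+\ell(p)$ on the $\delta$-neighbourhood $\Omega_\delta$ of $p_0+\Sigma^j(R)$. The image has capacity at least $A$, and it remains to show that it injects into the quotient.

By the choice of $\ell$, every non-zero element of $\Z^j$ displaces the image. Every other non-trivial group element acts on $P$ by an affine map whose linear part $g$ has $\operatorname{rank}(g-1)\ge5$. As in Lemma \ref{lem:generic}, for almost every $p_0$ all these elements displace $p_0+\Sigma^j$. For $\delta\le1$ the images lie in one compact set, so only finitely many of them need to be considered. These displace $\Omega_\delta$ when $\delta$ is small.
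\end{proof}

\begin{thebibliography}{99}

\bibitem{ABHS} A.~Abbondandolo, B.~Bramham, U.~L.~Hryniewicz and P.~A.~S.~Salom\~ao, \emph{Sharp systolic inequalities for Reeb flows on the three-sphere}, Invent. Math. \textbf{211} (2018), 687--778.

\bibitem{Problems} B.~Albach et al., \emph{Open problems in billiards and quantitative symplectic geometry}, arXiv:2602.12896.

\bibitem{AFO} P.~Albers, U.~Frauenfelder and A.~Oancea, \emph{Local systems on the free loop space and finiteness of the Hofer--Zehnder capacity}, Math. Ann. \textbf{367} (2017), 1403--1428.

\bibitem{BDHO} J.-F.~Barraud, M.~Damian, V.~Humili\`ere and A.~Oancea, \emph{Floer homology with DG coefficients. Applications to cotangent bundles}, arXiv:2404.07953.

\bibitem{Davis} M.~W.~Davis, \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem{DJ} M.~W.~Davis and T.~Januszkiewicz, \emph{Right-angled Artin groups are commensurable with right-angled Coxeter groups}, J. Pure Appl. Algebra \textbf{153} (2000), 229--235.

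\bibitem{FP} U.~Frauenfelder and A.~Pajitnov, \emph{Finiteness of $\pi_1$-sensitive Hofer--Zehnder capacity and equivariant loop space homology}, J. Fixed Point Theory Appl. \textbf{19} (2017), 3--15.

\bibitem{GM} Y.~Groman and W.~J.~Merry, \emph{The symplectic cohomology of magnetic cotangent bundles}, arXiv:1809.01085.

\bibitem{Guth} L.~Guth, \emph{Symplectic embeddings of polydisks}, Invent. Math. \textbf{172} (2008), 477--489.

\bibitem{Hirsch} M.~W.~Hirsch, \emph{Smooth regular neighborhoods}, Ann. of Math. \textbf{76} (1962), 524--530.

\bibitem{HZ} H.~Hofer and E.~Zehnder, \emph{Symplectic invariants and Hamiltonian dynamics}, Birkh\"auser, 1994.

\bibitem{Irie} K.~Irie, \emph{Hofer--Zehnder capacity of unit disk cotangent bundles and the loop product}, J. Eur. Math. Soc. \textbf{16} (2014), 2477--2497.

\bibitem{Kervaire} M.~Kervaire, \emph{Le th\'eor\`eme de Barden--Mazur--Stallings}, Comment. Math. Helv. \textbf{40} (1965), 31--42.

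\bibitem{Lacher} R.~C.~Lacher, \emph{Cell-like mappings. I}, Pacific J. Math. \textbf{30} (1969), 717--731.

\bibitem{Milnor} J.~Milnor, \emph{Whitehead torsion}, Bull. Amer. Math. Soc. \textbf{72} (1966), 358--426.

\bibitem{Stallings} J.~Stallings, \emph{Whitehead torsion of free products}, Ann. of Math. \textbf{82} (1965), 354--363.

\bibitem{Usher} M.~Usher, \emph{Many closed symplectic manifolds with infinite Hofer--Zehnder capacity}, Trans. Amer. Math. Soc. \textbf{364} (2012), 5913--5943.

\bibitem{Zehnder} E.~Zehnder, \emph{Remarks on periodic solutions on hypersurfaces}, in: Periodic solutions of Hamiltonian systems and related topics, Reidel, 1987, 267--279.

\end{thebibliography}

\end{document}
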